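# Hypocoercivity for nonlinear kinetic equations conserving mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nonlinear kinetic equation with one conservation law and a coercive collision operator relaxes exponentially in free energy if and only if its diffusion limit does. The equilibrium may have any log-concave energy profile, including Fermi–Dirac distributions and compactly supported polytropes. The rate is explicit, and no smallness, regularity or pointwise bound is required of the solution. For convex potentials, the density stays for all times within an explicit Wasserstein distance, of optimal order, from the solution of the nonlinear diffusion equation. The method extends to Poisson coupling. On the three-dimensional torus, every finite energy weak solution of the Vlasov–Poisson–BGK system for fermions converges exponentially, for any number of species with charges of either sign.

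## 1. Setting, method and main results

### 1.1. Nonlinear kinetic equations and their free energy

Let $\Omega$ be $\mathbb R^d$ or $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. We study nonnegative solutions, of mass $M>0$, to
$$\partial_tf+v\cdot\nabla_xf-\nabla_xV\cdot\nabla_vf=Q(f),\qquad f(0)=f_I,\qquad (x,v)\in\Omega\times\mathbb R^d.\tag{1.1}$$
The *collision operator* $Q$ acts on $v$, conserves mass and may be nonlinear. It vanishes on the *local equilibria*
$$G_\rho(v):=\gamma\big(\tfrac12|v|^2-\bar\mu(\rho)\big),\qquad G_0:=0,$$
where $\gamma$ is a given *energy profile* and $\bar\mu(\rho)$ is fixed by $\int G_\rho\,dv=\rho$. The basic example is the relaxation operator $Q(f)=\nu\,(G_{\rho_f}-f)$ of [13], with $\rho_f=\int f\,dv$. We write $E=\frac12|v|^2+V(x)$ and $\Gamma(s)=\int_s^\infty\gamma$.

**Assumption (H0).** *The profile $\gamma:\mathbb R\to[0,\infty)$ is continuous, log-concave, not identically zero, and strictly decreasing where it is positive. The potential $V\in C^2(\Omega)$ is nonnegative and, for some $K\ge0$, $C$ and $\mu_0$,*
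$$\nabla^2V\ge-K,\qquad |\nabla V|+|x\cdot\nabla V|\le C\,(1+V),\qquad \Gamma(E/2-\mu_0)\in L^1(dx\,dv).$$

On the torus, growth and moment conditions in $x$ are dropped throughout. Admissible profiles include $e^{-s}$ (Maxwell), $(1+e^s)^{-1}$ (Fermi–Dirac), $(-s)_+^k$ with $k>0$ (polytropes) and $(e^{-s}-1)_+$ (King).

The convex entropy $\beta(r):=\sup_s(-sr-\Gamma(s))$ satisfies
$$\beta(r)+sr+\Gamma(s)\ge0,\quad\text{with equality for } r=\gamma(s).\tag{1.2}$$
Let $\Psi(\mu):=\int\Gamma(\frac12|v|^2-\mu)\,dv$, so that $\Psi'(\bar\mu(\rho))=\rho$. By (1.2), any $g(v)\geq0$ of mass $\rho$ satisfies
$$\int\big(\beta(g)+\tfrac12|v|^2g\big)\,dv\ \ge\ \Phi(\rho):=\rho\,\bar\mu(\rho)-\Psi(\bar\mu(\rho)),\tag{1.3}$$
with equality for $g=G_\rho$. The function $\Phi$ is convex and superlinear, with $\Phi'=\bar\mu$. The *pressure* and the *temperature* are
$$p(\rho):=\Psi(\bar\mu(\rho))=\frac1d\int|v|^2G_\rho\,dv,\qquad\theta(\rho):=\frac{p(\rho)}\rho .$$

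The *free energy* and its macroscopic and microscopic parts are
$$\mathcal F[f]:=\iint(\beta(f)+Ef)-c_0,\qquad \mathcal E[\rho]:=\int(\Phi(\rho)+V\rho)-c_0,\qquad h[f]:=\mathcal F[f]-\mathcal E[\rho_f]\ge0 .$$
By (1.2) with $s=E/2-\mu_0$, the functional $\mathcal F$ is bounded below and lower semicontinuous in $L^1$, and a bound on $\mathcal F[f]$ bounds $\iint(Ef+|\beta(f)|)$. Let $\mathcal D$ be the set of densities of mass $M$ with finite second moment and finite $\mathcal E$. We choose $c_0$ so that $\inf_{\mathcal D}\mathcal E=0$.

Let $M(\mu):=\iint\gamma(E-\mu)$, and suppose that $F=\gamma(E-\mu_\infty)$ has its density in $\mathcal D$. Then (1.2) with $s=E-\mu_\infty+a\mathbf 1_{f<F}$ gives
$$\tfrac12\|f-F\|_{L^1}\le\mathcal F[f]/a+M(\mu_\infty)-M(\mu_\infty-a),\qquad a>0 .$$
Hence $\|f-F\|_{L^1}^2\le C\,\mathcal F[f]$ whenever $M(\cdot)$ is Lipschitz near $\mu_\infty$.

For linear equations, Dolbeault, Mouhot and Schmeiser [14] derived exponential decay in $L^2$ from *microscopic* and *macroscopic coercivity*, together with an elliptic regularity estimate. The nonlinear relaxation model motivates their last section, where its linearization is treated for a family of profiles. The nonlinear results that we know of rely on smallness or on pointwise bounds. For fermions on the torus, [19, 22] assume that the datum lies between two equilibria. For the porous medium Fokker–Planck operator, Carrillo, Koo and Song [9] describe convergence to equilibrium as open, and prove it under pointwise bounds on the macroscopic quantities.

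We show that the two coercivity assumptions suffice in the nonlinear setting, and that the macroscopic one is necessary (Theorem 3). The same tool quantifies the diffusion limit (Theorem 4) and handles a Coulomb field (Theorem 10). Log-concavity excludes the heavy-tailed profiles of [14, Section 4.2], about which we prove nothing.

### 1.2. The diffusion limit and the coercivity assumptions

The moments $(\rho,j,S)=\int(1,v,v\otimes v)f\,dv$ of a solution satisfy
$$\partial_t\rho+\nabla\cdot j=0,\qquad\partial_tj+\nabla\cdot S+\rho\,\nabla V=b,\tag{1.4}$$
with $b=\int v\,Q(f)\,dv$. We call *admissible curve with force $b$* any narrowly continuous family $(f(t))_{t\ge0}$ of nonnegative functions of mass $M$ such that:

- $\mathcal F[f(t)]$ and $\int|x|^2\rho$ are locally bounded;
- (1.4) holds in the sense of distributions;
- $(1+|x|)\,b\in L^1_{\rm loc}(dt;L^1(dx))$, and $b=0$ where $\rho=0$.

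Let $\|b\|_\rho^2:=\int|b|^2/\rho$, and let $W$ be the quadratic Wasserstein distance between measures of mass $M$. Lemma 5 below gives $\|j\|_\rho^2\le2h$. By [2, Theorem 8.3.1],
$$W(\rho(s),\rho(t))\le\int_s^t\sqrt{2h}\,.\tag{1.5}$$

**Assumption (H1)** (microscopic coercivity). *There are $\lambda_m,C_m>0$ such that, along the curve,*
$$\mathcal F(t)+\lambda_m\int_s^th\le\mathcal F(s)\quad\text{for }0\le s\le t,\qquad\text{and}\qquad\|b\|_\rho^2\le C_m\,h .$$

If $b=-\nu j$ with $\nu$ large, then formally $f\approx G_\rho$, and $\rho$ is close to the solution of
$$\nu\,\partial_t\sigma=\nabla\cdot\big(\nabla p(\sigma)+\sigma\nabla V\big).\tag{1.6}$$
Along (1.6) one has $\nu\frac d{dt}\mathcal E=-\mathcal I$, where $\mathcal I[\sigma]:=\|\nabla p(\sigma)+\sigma\nabla V\|_\sigma^2$. We set $\mathcal I[\sigma]=\infty$ if $p(\sigma)\notin W^{1,1}_{\rm loc}$.

**Assumption (H2)** (macroscopic coercivity). *There is $\lambda_M>0$ such that $\mathcal I\ge2\lambda_M\,\mathcal E$ on $\mathcal D$.*

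### 1.3. The modified entropy and the main result

The following estimate, proved in Section 2, takes the place of elliptic regularity.

**Proposition 1.** *Assume (H0), where $K$ may here be negative. Let $f$ be an admissible curve and let $\omega\in\mathcal D$ have compact support. Let $T$ be the optimal map from $\rho(t)$ to $\omega$, and $w(t):=\frac12W^2(\rho(t),\omega)$. Then $w'=\int j\cdot(x-T)$ and, in the sense of distributions,*
$$w''\le2h+\mathcal E[\omega]-\mathcal E[\rho]+Kw+\int b\cdot(x-T)\,dx .\tag{1.7}$$

Any $\omega\in\mathcal D$ is a limit, for $W$ and for $\mathcal E$, of compactly supported densities. To see this, truncate $\omega$ and spread the missing mass on a fixed bounded set where $\omega$ is bounded. If $\|b\|_\rho\in L^1_{\rm loc}$, it follows that for every $\omega\in\mathcal D$,
$$w''\le2h+\mathcal E[\omega]-\mathcal E[\rho]+Kw+\|b\|_\rho\sqrt{2w}\,.\tag{1.8}$$
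The constant curve $G_\rho$ has force $\nabla p(\rho)+\rho\nabla V$. For this curve (1.8) reduces to the HWI inequality (see [21] for the Maxwellian case):
$$\mathcal E[\rho]-\mathcal E[\omega]\le\sqrt{\mathcal I[\rho]}\;W(\rho,\omega)+\tfrac K2W^2(\rho,\omega).\tag{1.9}$$

Our corrector is the time derivative of a Moreau envelope of $\mathcal E$:
$$y(t):=\inf_{\omega\in\mathcal D}\big\{\mathcal E[\omega]+L\,W^2(\rho(t),\omega)\big\},\qquad L:=K+\lambda_M .$$

**Lemma 2.** *Assume (H0) and (H2). Along an admissible curve with $\|b\|_\rho\in L^2_{\rm loc}$,*
$$|y'|\le\sqrt{8L\,\mathcal E\,h}\qquad\text{and}\qquad y''\le4L\,h+\|b\|_\rho^2-\tfrac15\lambda_M\,\mathcal E .$$

*Proof.* We have $y\le\mathcal E[\rho]$, and $\sqrt y$ is a $\sqrt L$-Lipschitz function of $\rho$ for the distance $W$. The first bound follows from (1.5).

Let $y_\omega:=\mathcal E[\omega]+2Lw$. Since $K\le L$ and $\|b\|_\rho\sqrt{2w}\le Lw+\|b\|_\rho^2/(2L)$, inequality (1.8) gives
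$$y_\omega''-2L\,y_\omega\le4Lh+\|b\|_\rho^2-2L\,\mathcal E[\rho].\tag{1.10}$$
The right hand side does not depend on $\omega$. Let $y_0$ solve the corresponding equation, and let $k=\sqrt{2L}$. Then (1.10) says that $e^{kt}(y_\omega-y_0)$ is a concave function of $e^{2kt}$. This property passes to the infimum, so $y$ satisfies (1.10) too. It remains to show that
$$\mathcal E[\rho]-y\ge\frac{\lambda_M}{10L}\,\mathcal E[\rho].\tag{1.11}$$

By tightness and lower semicontinuity, $\mathcal E+2L\,W^2(\rho,\cdot)$ has a minimizer $\omega$. Write $W=W(\rho,\omega)$ and $\Delta:=\mathcal E[\rho]-\mathcal E[\omega]\ge2LW^2$. Comparing $\omega$ with $(\mathrm{id}+s\zeta)_\#\omega$ for $\zeta\in C_c^\infty$, we get
$$\Big|\int\big(p(\omega)\,\nabla\cdot\zeta-\omega\,\nabla V\cdot\zeta\big)\Big|\le4LW\,\|\zeta\|_{L^2(\omega)} .$$
The differentiation in $s$ is justified by $p(2\omega)\le C\,p(\omega)\in L^1$, see Lemma 5. Thus $\mathcal I[\omega]\le16L^2W^2\le8L\Delta$, and (H2) gives
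$$\mathcal E[\rho]=\Delta+\mathcal E[\omega]\le5L\Delta/\lambda_M .$$
Since $\mathcal E[\rho]-y\ge\Delta-LW^2\ge\Delta/2$, this proves (1.11). ∎

The coefficients of $\|b\|_\rho^2$ and $\mathcal E$ in the second inequality do not involve $K$. Section 4 depends on this fact.

**Theorem 3.** *Assume (H0).*

*(i) If (H2) holds, every admissible curve satisfying (H1) obeys*
$$\mathcal F[f(t)]\le2\,e^{-\lambda t}\,\mathcal F[f_I]\quad\text{for all }t\ge0,\qquad\lambda=\frac{\lambda_m\,\lambda_M}{7\,(5K+5\lambda_M+C_m+\lambda_m^2)} .$$

*(ii) Conversely, suppose that there is $t_0>0$ such that each $G_\rho$, $\rho\in\mathcal D$, is the initial value of an admissible curve with $\mathcal F$ nonincreasing and $\mathcal F(t_0)\le\frac12\mathcal F(0)$. Then (H2) holds.*

*Proof.* (i) Define the *modified entropy*
$$\mathsf H:=\mathcal F+\varepsilon\,y',\qquad\varepsilon:=\frac{\lambda_m}{5L+C_m+\lambda_m^2}.$$
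Since $|y'|\le\sqrt{2L}\,\mathcal F$ and $\varepsilon\sqrt{2L}\le1/\sqrt{10}$, we have $\frac23\mathcal F\le\mathsf H\le\frac43\mathcal F$ almost everywhere. By (H1) and Lemma 2, in the sense of distributions,
$$\mathsf H'\le-\big(\lambda_m-\varepsilon(4L+C_m)\big)h-\tfrac15\varepsilon\lambda_M\mathcal E\le-\tfrac15\varepsilon\lambda_M\,\mathcal F\le-\tfrac17\varepsilon\lambda_M\,\mathsf H .$$
This gives the estimate for almost every $t$, and then for every $t$ because $\mathcal F$ is nonincreasing.

(ii) Fix $\rho_I\in\mathcal D$ with $\mathcal I:=\mathcal I[\rho_I]<\infty$, and let $W(t):=W(\rho(t),\rho_I)$. Since $\mathcal F(0)=\mathcal E[\rho_I]$, inequality (1.9) yields
$$2h(t)\le2\big(\mathcal E[\rho_I]-\mathcal E[\rho(t)]\big)\le\mathcal I+(K+1)W^2 .$$
By (1.5), $W'\le(\mathcal I+(K+1)W^2)^{1/2}$. Hence $\mathcal I+(K+1)W^2\le\mathcal I\cosh^2(\sqrt{K+1}\,t)$. Taking $t=t_0$ gives $\mathcal E[\rho_I]\le\mathcal I\cosh^2(\sqrt{K+1}\,t_0)$. ∎

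The derivative of $W^2$ was used as a corrector by Carrillo, Choi and Tse [7] for damped Euler equations. The closest earlier work is that of Lu [17], which inspired our approach. He uses this corrector, with the equilibrium as target, for the linear kinetic Fokker–Planck equation with a convex potential; see [18] for a mean-field extension. The comparison of couplings in Section 2.2 is the one he uses.

His estimate of the pressure tensor rests on the factorization of the Maxwellian and on Gaussian integrals, which are not available for other profiles. We replace it by a change of variables in velocity (Lemma 5). The Moreau envelope then removes the convexity assumption.

### 1.4. Distance to the diffusion limit

For convex $V$ on $\mathbb R^d$, equation (1.6) has a unique gradient flow solution with $\sigma(0)=\rho_I\in\mathcal D$ [2, Theorems 11.2.1 and 11.2.8]. It satisfies $W^2(\sigma(t),\rho_I)\le t\,\mathcal E[\rho_I]/\nu$ and
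$$\frac\nu2\,\frac{d^+}{dt}W^2(\sigma(t),\omega)\le\mathcal E[\omega]-\mathcal E[\sigma(t)]\qquad\text{for all }\omega\in\mathcal D,\ t>0.\tag{1.12}$$

**Theorem 4.** *Assume (H0) with $\Omega=\mathbb R^d$ and $K=0$. Let $f$ be an admissible curve with $b=-\nu j$ which satisfies (H1) with $\lambda_m\ge\nu$. Then*
$$\sup_{t\ge0}\,W(\rho(t),\sigma(t))\le\frac3\nu\sqrt{\mathcal F[f_I]}\,.$$

*Proof.* Write $\mathcal F_I=\mathcal F[f_I]$. By Proposition 1 and approximation, $w''+\nu w'\le2h+\mathcal E[\omega]-\mathcal E[\rho]$ for every fixed $\omega\in\mathcal D$. By (1.5), $w'(0+)\le W(\rho_I,\omega)\sqrt{2\mathcal F_I}$. Hence both one-sided derivatives of $w$ at any $t>0$ are at most
$$e^{-\nu t}\,W(\rho_I,\omega)\sqrt{2\mathcal F_I}+\frac{\mathcal E[\omega]}\nu+\int_0^te^{-\nu(t-s)}\big(2h(s)-\mathcal E[\rho(s)]\big)\,ds .$$
Take $\omega=\sigma(t)$ here and $\omega=\rho(t)$ in (1.12). Adding the two partial derivatives [2, Lemma 4.3.4], we obtain for almost every $t$
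$$\frac12\frac d{dt}W^2(\rho,\sigma)\le e^{-\nu t}\sqrt{\frac{2t}\nu}\,\mathcal F_I+2\int_0^te^{-\nu(t-s)}h\,ds+\Big(\frac{\mathcal E[\rho(t)]}\nu-\int_0^te^{-\nu(t-s)}\mathcal E[\rho(s)]\,ds\Big).$$
Integrate over $(0,t_1)$. The first term contributes at most $\sqrt{\pi/2}\,\mathcal F_I/\nu^2$. The second contributes at most $2\mathcal F_I/\nu^2$, by (H1). The third contributes
$$\frac1\nu\int_0^{t_1}e^{-\nu(t_1-s)}\mathcal E[\rho(s)]\,ds\le\frac{\mathcal F_I}{\nu^2}.$$
The result follows from $2(3+\sqrt{\pi/2})<9$. ∎

For relaxation operators, the limit was obtained in [13] by compactness, without a rate. See [5] for nonlinear Fokker–Planck operators. Theorem 4 allows vacuum, free boundaries and ill-prepared data.

### 1.5. A test case: the harmonic potential

Let $V=\frac\kappa2|x|^2$ and $b=-\nu j$. The centre of mass solves $\ddot X+\nu\dot X+\kappa X=0$. Translating $f$ in phase space shows that $\mathcal F\ge\frac M2(|\dot X|^2+\kappa|X|^2)$, so no decay rate valid for all data can exceed $\min(\nu,4\kappa/\nu)$.

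For the relaxation operator, Theorem 3 will give $\lambda=\nu\kappa/(35\kappa+21\nu^2)$. This is optimal up to a numerical factor, for every profile and dimension. The same equation shows that $X$ moves by about $\dot X(0)/\nu$ in the initial layer, so the order $1/\nu$ in Theorem 4 is also optimal.

## 2. The second derivative of the Wasserstein distance

### 2.1. An inequality for the pressure tensor

The function $\gamma(\frac12|v|^2+u-\mu)\mathbf 1_{u>0}$ is log-concave in $(u,v,\mu)$. By Prékopa's theorem, its integral $\Psi(\mu)$ is log-concave. Therefore $\theta=(\Psi/\Psi')\circ\bar\mu$ is nondecreasing.

Let $e(\rho):=\Phi(\rho)/\rho$. Since $\rho\,e'(\rho)=\theta(\rho)$, the function $e$ is increasing and *convex in $\log\rho$*. In particular,
$$R(\rho,n):=\rho\,\big[2e(\rho^{3/2}n^{-1/2})+e(n)-3e(\rho)\big]\ge0\qquad\text{for }\rho,n>0 .$$

**Lemma 5.** *Let $g(v)\ge0$ have moments $\rho>0$, $j$ and $S$. Let $P:=S-j\otimes j/\rho$, and let $h_g$ be the deficit in (1.3). For any positive definite symmetric matrix $A$, with $n:=\rho/\det A$,*
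$$\operatorname{tr}S-P:A\le2h_g+\rho\,e(n)-\rho\,e(\rho)-R(\rho,n).\tag{2.1}$$
*Moreover $|j|^2/\rho\le2h_g$ and $p(2\rho)\le C_d\,p(\rho)$.*

*Proof.* Apply (1.3) to $v\mapsto g(j/\rho+A^{-1/2}v)$, whose mass is $\rho\sqrt{\det A}$. After division by $\sqrt{\det A}$, this reads
$$\int\beta(g)\,dv+\tfrac12P:A\ge\rho\,e\big(\rho\sqrt{\det A}\big).$$
Since $\int\beta(g)\,dv=h_g+\rho\,e(\rho)-\frac12\operatorname{tr}S$, we obtain
$$\operatorname{tr}S-P:A\le2h_g+2\rho\,e(\rho)-2\rho\,e\big(\rho\sqrt{\det A}\big),$$
which is (2.1). The choice $A=\mathrm{Id}$ gives the bound on $j$, a case already found in [4]. The choice $g=G_\rho$, $A=16^{1/d}\,\mathrm{Id}$ gives $\theta(2\rho)\log2\le e(4\rho)-e(\rho)\le C_d\,\theta(\rho)$. ∎

### 2.2. Proof of Proposition 1

We prove a stronger statement. If $R_*\ge0$ is lower semicontinuous and $R_*(\rho)\le R(\rho,n)$ for all positive values $n$ of $\omega$, then
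$$w''+\int R_*(\rho)\,dx\le2h+\mathcal E[\omega]-\mathcal E[\rho]+Kw+\int b\cdot(x-T)\,dx .\tag{2.2}$$

We use the theorems of Brenier and McCann [24, Theorems 2.12 and 4.8] and their periodic version [11]. The optimal map from a density $\rho$ to a density $\omega$ is $T=\nabla\varphi$ with $\varphi$ convex, and it is unique $\rho$-almost everywhere. The absolutely continuous part $A$ of $D^2\varphi$ satisfies $\det A=\rho/\omega(T)$, $\rho$-almost everywhere. On the torus, $T-x$ is periodic and bounded. On $\mathbb R^d$, $T$ is bounded because $\omega$ has compact support.

*Step 1: regularization.* Let $\xi:=b-\rho\nabla V$. By (H0), $\xi$ and $x\cdot\xi$ belong to $L^1_{\rm loc}(dt;L^1)$. Denote by an index $r$ the convolution in $(t,x)$ with
$$\alpha_r(t)\,c_r\exp\big(-\sqrt{1+|x/r|^2}\big),$$
where $\alpha_r$ is a compactly supported mollifier and $c_r$ normalizes the mass. The moments of $f_r$ are smooth and $\rho_r>0$. With $u:=j_r/\rho_r$, $P_r:=S_r-j_r\otimes j_r/\rho_r$ and $a:=\partial_tu+u\cdot\nabla u$, equations (1.4) give
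$$\partial_t\rho_r+\nabla\cdot(\rho_ru)=0,\qquad\rho_r\,a=\xi_r-\nabla\cdot P_r .$$
The spatial gradient of the kernel is at most $1/r$ times the kernel. By Cauchy–Schwarz, $|\nabla P_r|\le C_r\operatorname{tr}S_r$. Hence $t\mapsto\rho_ra$ is continuous with values in $L^1$.

*Step 2: comparison of couplings.* Fix $t$, and let $T_r=\nabla\varphi_r$ be the optimal map from $\rho_r(t)$ to $\omega$. The flow $X_s$ of $u$, started at time $t$, exists almost everywhere and sends $\rho_r(t)$ to $\rho_r(t+s)$ [2, Proposition 8.1.8]. Thus $w_r:=\frac12W^2(\rho_r,\omega)$ satisfies
$$w_r(t+s)\le q(s):=\frac12\int|X_s-T_r|^2\rho_r(t)\,dx,\qquad w_r(t)=q(0).$$
We claim that $q$ is $C^2$, with $q''$ bounded locally uniformly in $t$, and that
$$q'(0)=\int j_r\cdot(x-T_r),\qquad q''(0)=\int\operatorname{tr}S_r-\int P_r:D^2\varphi_r+\int\xi_r\cdot(x-T_r).\tag{2.3}$$
On the torus, this follows by differentiating twice and integrating by parts.

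On $\mathbb R^d$, expand the square. The term $\frac12\int|x|^2\rho_r(t+s)$ is, up to a constant, the time mollification of $\frac12\int|x|^2\rho$. Testing (1.4) with cutoffs shows that the latter has second derivative $\int(\operator{tr}S+x\cdot\xi)$. In (2.3), $\int\xi_r\cdot x$ stands accordingly for $\alpha_r*\int\xi\cdot x$.

The term $\int X_s\cdot T_r\,\rho_r(t)$ has second derivative $\int a(t+s,X_s)\cdot T_r\,\rho_r(t)$. This is bounded and continuous in $s$, because $a(t+s,X_s)$ is pointwise continuous and its norm in $L^1(\rho_r(t))$ equals $\|\rho_ra(t+s)\|_{L^1}$. The integration by parts is legitimate since $P_r\in W^{1,1}$ and $T_r$ is bounded. This proves the claim.

It follows that $w_r$ is locally semiconcave, with $w_r'(t)=q'(0)$ and $w_r''(t)\le q''(0)$ for almost every $t$. The singular part of $w_r''$ is nonpositive.

*Step 3: the pressure term.* Since $P_r\ge0$, the singular part of $D^2\varphi_r$ may be dropped in (2.3). Apply Lemma 5 to $f_r(t,x,\cdot)$, with $n=\omega(T_r(x))$. As $\int\rho_r\,e(\omega(T_r))=\int\Phi(\omega)$, we obtain
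$$w_r''+\int R_*(\rho_r)\le\iint\big(2\beta(f_r)+|v|^2f_r\big)-3\int\Phi(\rho_r)+\int\Phi(\omega)+\int\xi_r\cdot(x-T_r).$$

*Step 4: the limit $r\to0$.* We have $\rho_r\to\rho$ for $W$, locally uniformly in $t>0$, so $w_r\to w$. By Jensen's inequality, $\iint\beta(f_r)\le\alpha_r*\iint\beta(f)$.

The integrals of $R_*(\rho_r)$ and $\Phi(\rho_r)$ pass to the lower limit by Fatou's lemma. For the latter we use $\Phi(\rho)\ge\rho\,(e(1)+\theta(1)\log\rho)$ and the convergence of second moments.

Up to additive constants, the convex functions $\varphi_r$ are locally precompact. Any limit has gradient $T$, $\rho$-almost everywhere, by uniqueness. So $T_r\to T$ boundedly and in $\rho(t)$-measure. Since $\xi$ and $j$ vanish where $\rho=0$, the terms containing $T_r$ converge. This gives the formula for $w'$, and
$$w''+\int R_*(\rho)\le2h+\int\Phi(\omega)-\int\Phi(\rho)+\int\xi\cdot(x-T).$$
Finally, $\nabla V(x)\cdot(T-x)\le V(T)-V(x)+\frac K2|T-x|^2$, which yields (2.2). ∎

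### 2.3. Criteria for macroscopic coercivity

Part (a) of the next lemma is classical, and part (c) is a Holley–Stroock argument; compare [8] for both.

**Lemma 6.** *Under (H0), Assumption (H2) holds in each of the following cases.*

*(a) $\Omega=\mathbb R^d$ and $\nabla^2V\ge\kappa>0$, with $\lambda_M=\kappa$.*

*(b) $\Omega=\mathbb T^d$ and $V=0$, with $\lambda_M=\pi^2\,\theta(M)$.*

*(c) $\gamma$ is the Fermi–Dirac profile and $V=V_0+\psi$, where $\psi$ is bounded and $V_0$ satisfies (H0) and (a) or (b). Then $\lambda_M=\lambda_0\,e^{-2\|\psi\|_\infty}$, with $\lambda_0=\kappa$ or $\pi^2$ respectively.*

*Proof.* (a) Use (1.9) with $K=-\kappa$, maximize over $W$ and minimize over $\omega$.

(b) Convexity in $\log\rho$ gives $e(\rho)\ge e(M)+\theta(M)\log(\rho/M)$. Combining this with Talagrand's inequality on the torus [21], we get
$$\mathcal E[\rho]\ge\theta(M)\int\rho\log(\rho/M)\ge2\pi^2\theta(M)\,W^2(\rho,M).$$
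By (1.9), $\mathcal E^2\le\mathcal I\,W^2(\rho,M)$, and (b) follows.

(c) Here $\gamma\le\Gamma$, $|\gamma'|\le\gamma$ and $|\gamma''|\le|\gamma'|$. So $\theta\ge1$, and the functions $\log\Psi'$ and $\log\Psi''$ are $1$-Lipschitz. Given $\rho$, let $\chi:=\bar\mu(\rho)+V\in[-\infty,\infty)$ and $\hat\rho:=\Psi'(\chi-V_0)\le e^{\|\psi\|_\infty}\rho$. By the chain rule,
$$\nabla p(\hat\rho)+\hat\rho\,\nabla V_0=\frac{\hat\rho}\rho\,\big(\nabla p(\rho)+\rho\,\nabla V\big).$$
Thus $\mathcal I_{V_0}[\hat\rho]\le e^{\|\psi\|_\infty}\mathcal I_V[\rho]$. On the other hand, by Legendre duality and Taylor's formula,
$$\mathcal E_V[\rho]=\min_{c\in\mathbb R}\int\big(\Phi(\rho)+(V-c)\rho+\Psi(c-V)\big)\,dx=\min_{c\in\mathbb R}\int\!\!\int_\chi^c(c-s)\,\Psi''(s-V)\,ds\,dx .$$
The same formula holds for $V_0$ and $\hat\rho$, with the same $\chi$, when $\mathcal E_{V_0}$ is normalized at the mass of $\hat\rho$. Hence $\mathcal E_V[\rho]\le e^{\|\psi\|_\infty}\mathcal E_{V_0}[\hat\rho]$. Since (H2) holds for $V_0$ with constant $\lambda_0$ at every mass, the result follows. ∎

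## 3. Collision operators

### 3.1. Relaxation operators

Let $Q(f)=\nu(G_{\rho_f}-f)$, and let $Z_t$ be the Hamiltonian flow of $E$. Mild solutions are defined by
$$f(t)=e^{-\nu t}f_I\circ Z_{-t}+\nu\int_0^te^{-\nu(t-s)}\,G_{\rho(s)}\circ Z_{s-t}\,ds .$$
The map $f\mapsto G_{\rho_f}$ preserves order and mass, so it is $1$-Lipschitz in $L^1$. Picard iteration gives a unique global solution in $C(\mathbb R^+;L^1)$.

The functional $\mathcal F$ is convex and invariant under $Z_t$, and $\mathcal F[G_{\rho_f}]=\mathcal F[f]-h[f]$. Every iterate therefore satisfies $\mathcal F\le\mathcal F[f_I]$, and so does the limit. By uniqueness, $\mathcal F$ is nonincreasing. Jensen's inequality then gives
$$\mathcal F(t)\le\mathcal F(s)-\nu e^{-\nu(t-s)}\int_s^th ,$$
and subdividing $(s,t)$ removes the exponential. Equations (1.4) follow by using cutoffs in $v$, with $b=-\nu j$. Thus (H1) holds with $\lambda_m=\nu$ and $C_m=2\nu^2$.

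**Theorem 7.** *Assume (H0). If (H2) holds, then for every $f_I\ge0$ of mass $M$ with finite free energy and second moment, the solution of the relaxation model satisfies*
$$\mathcal F[f(t)]\le2\exp\Big(-\frac{\nu\,\lambda_M\,t}{35(K+\lambda_M)+21\nu^2}\Big)\,\mathcal F[f_I].$$
*If (H2) fails, no estimate $\mathcal F[f(t)]\le Ce^{-\lambda t}\mathcal F[f_I]$ with $\lambda>0$ holds for all such data.*

Theorem 4 also describes the case without confinement. Let $\Omega=\mathbb R^d$, $V=0$ and $\gamma(s)=(-s)_+^k$. Then (1.6) is the porous medium equation with exponent $m=1+1/(k+d/2)$. Its flow contracts $W$, so the Barenblatt source solution $B$ of mass $M$ satisfies
$$W(\rho(t),B(t))\le\frac3\nu\sqrt{\mathcal F[f_I]}+\Big(\int|x|^2\rho_I\Big)^{1/2}\qquad\text{for all }t>0.$$
In self-similar variables, $\rho$ therefore converges to the Barenblatt profile at the rate $t^{-1/(d(m-1)+2)}$. Translations show that this rate is optimal.

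### 3.2. The porous medium Fokker–Planck operator

Let $Q(f)=\Delta_vf^m+\nabla_v\cdot(vf)$ with $m>1$. Here $\beta(r)=r^m/(m-1)$, the profile is a polytrope, and $b=-j$. Lemma 6(a), applied in the variable $v$, is the generalized logarithmic Sobolev inequality, which holds for all $m>1$ [8]. It states that
$$D[f]:=\iint f\,|\nabla_v\beta'(f)+v|^2\ge2h[f].$$

**Theorem 8.** *Assume (H0) and (H2). Let $f\geq0$ be a weak solution with finite free energy and second moment, such that $\mathcal F(t)+\int_s^tD\le\mathcal F(s)$ for $0\le s\le t$. Then Theorem 3(i) holds with $\lambda_m=C_m=2$.*

By Lemma 6(b), this removes all the conditional bounds of [9, Theorem 1.1], for every $m>1$ and $d\geq1$. As in [9], we do not address existence; see [5].

Theorem 8 also applies to $\partial_tf+v\cdot\nabla_xf=\Delta_vf^m$ on $\mathbb R^{2d}$, for $1<m<1+1/d$. Define $\alpha>0$ by $1+2\alpha=2/(1+d(m-1))$. With $\tau=1+t$, set
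$$f=\tau^{-d(1+2\alpha)}g(\log\tau,z,u),\qquad z=x/\tau^{1+\alpha},\qquad u=v/\tau^\alpha-(1+\alpha)z .$$
Then
$$\partial_sg+u\cdot\nabla_zg-\alpha(1+\alpha)\,z\cdot\nabla_ug=\Delta_ug^m+(1+2\alpha)\nabla_u\cdot(ug).$$
Up to constants, this is the previous equation with a harmonic potential. Solutions for which $g$ is as in Theorem 8 therefore approach the fundamental solution in $L^1$ at an explicit algebraic rate. Brigati, Carlier and Dolbeault [6] found this fundamental solution and its self-similar formulation, and proved convergence for data trapped between two profiles.

### 3.3. Scattering with Pauli exclusion

Let $\gamma$ be the Fermi–Dirac profile, $\mathfrak M=e^{-|v|^2/2}$, and
$$Q(f)=\int k(v,v')\big[\mathfrak M\,(1-f)f'-\mathfrak M'(1-f')f\big]\,dv',$$
where primes denote evaluation at $v'$. The kernel $k$ is symmetric, with $0<k_0\le k\le k_1$.

**Theorem 9.** *Let $V$ be as in Lemma 6(c), and let $0\le f_I\le\gamma(E-\mu_+)$. Then the mild solution satisfies $\mathcal F[f(t)]\le2e^{-\lambda t}\mathcal F[f_I]$, where $\lambda>0$ depends only on $d$, $V$, $k_0$, $k_1$ and $\mu_+$.*

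*Proof.* On the set $0\le f\le\gamma(E-\mu_+)$, the map $f\mapsto f+Q(f)/\nu$ preserves order and mass if $\nu$ is large. The iteration of Section 3.1 gives existence, comparison and $L^1$ stability.

Suppose first that $f_I\ge\gamma(E-\mu_-)$ for some $\mu_-$. Let $n:=\mathfrak M(1-f)$ and $\chi:=\log(f/n)$. Then $\chi+V$ is bounded, which justifies the identity $\mathcal F'=-\int D\,dx$ with
$$D=\frac12\iint k\,n\,n'\,(e^\chi-e^{\chi'})(\chi-\chi')\,dv\,dv' .$$
Set $a:=\int n\,dv\ge c(\mu_+)>0$, $e^\mu:=\rho/a$ and $G:=\gamma(\frac12|v|^2-\mu)$. Then
$$D\ge k_0a\int n\,(e^\chi-e^\mu)(\chi-\mu)\,dv=k_0a\int\frac{f-G}{1-G}\,\big(\beta'(f)-\beta'(G)\big)\,dv\ge k_0a\,h_f .$$
The last step uses convexity of $\beta$ and $\Psi(\mu)-\mu\rho\ge-\Phi(\rho)$.

Next, $Q(G_\rho)=0$, $G_\rho\le C\rho\,\mathfrak M$ and $h_f\ge\int f\log(f/G_\rho)\,dv$. The weighted Pinsker inequality [3, Theorem 2.1] therefore gives
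$$|b|\le C\int(1+|v|)\,|f-G_\rho|\,dv\le C\sqrt{\rho\,h_f}\,.$$
So (H1) and (H2) hold with constants independent of $\mu_-$ and of the mass. For general data, apply Theorem 3 to $\max(f_I,\gamma(E-\mu_-))$ and let $\mu_-\to-\infty$. ∎

Compared with [19, 22], this allows a nonconvex confining potential and requires no lower bound on the datum.

## 4. Fermi–Dirac plasmas

### 4.1. The model

Let $\Omega=\mathbb T^3$ and $\gamma(s)=(1+e^s)^{-1}$. We consider finitely many species, with total masses $M_i>0$, charges $z_i\in\mathbb R$ and potentials $V_i\in C^2(\mathbb T^3)$:
$$\partial_tf_i+v\cdot\nabla_xf_i-\nabla(V_i+z_i\phi)\cdot\nabla_vf_i=\nu\,(G_{\rho_i}-f_i),\qquad-\Delta\phi=\sum_iz_i(\rho_i-M_i).\tag{4.1}$$
Electrons and holes in a semiconductor are an example, the doping being included in the $V_i$. The free energy is
$$\mathcal F:=\sum_i\iint\big(\beta(f_i)+(\tfrac12|v|^2+V_i)f_i\big)+\frac12\int|\nabla\phi|^2-c_0=h+\mathcal E,$$
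where $h=\sum_ih_i$, $h_i=h[f_i]$ and $\min\mathcal F=0$.

By strict convexity there is a unique minimizer $F_i=\gamma(\frac12|v|^2+V_i+z_i\phi_\infty-\mu_i)$. Its densities $\rho_{i,\infty}$ lie in $L^{5/3}$, so $\phi_\infty$ is bounded. Hence they are bounded above and away from zero, and $\phi_\infty\in C^2$. The free energy controls $\sum_i\|f_i-F_i\|_{L^1}^2+\|\nabla(\phi-\phi_\infty)\|_{L^2}^2$.

A *weak solution* is a weakly continuous distributional solution with $0\le f_i\le1$ and locally bounded kinetic energy. This is the class obtained by mollifying the field and passing to the limit with velocity averaging. We assume no energy inequality.

**Theorem 10.** *There is $\lambda>0$, depending only on $\nu$ and $(M_i,z_i,V_i)$, such that every weak solution of (4.1) satisfies*
$$\mathcal F(t)\le C\,e^{-\lambda t}\,\mathcal F(0)\qquad\text{for all }t\ge0 .$$
*The constant $C$ depends in addition on an upper bound for $\mathcal F(0)$.*

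The published rates with Poisson coupling in this setting concern the linear Fokker–Planck operator. They assume a weak coupling [16], data close to equilibrium [15], or dimension one [1]. Here the collisions have no smoothing effect, and opposite charges attract each other.

### 4.2. A gain of integrability

Write $\tilde\rho_i=\rho_i-\rho_{i,\infty}$ and $\tilde\phi=\phi-\phi_\infty$. Constants $C_A$ may depend on an upper bound $A$ for $\mathcal F$.

Since $f_i\le1$, the kinetic energy bounds $\|\rho_i\|_{5/3}$ and $\|j_i\|_{5/4}$. By Sobolev's inequality it also bounds $\|\phi\|_\infty$ and $\|\nabla\phi\|_{5/2}$. In particular $\rho_i\nabla\phi\in L^1$, and the balance laws of mass and momentum hold.

For the Fermi–Dirac profile, $\Phi''\ge\max\big(1/\rho,\,c(1+\rho)^{-1/3}\big)$, and $e(\rho)\sim c\rho^{2/3}$ as $\rho\to\infty$. Expanding $\Phi$ about $\rho_{i,\infty}$ gives
$$\int\rho_i\log\frac{\rho_i}{\rho_{i,\infty}}+\int\frac{\tilde\rho_i^{\,2}}{(1+\rho_i)^{1/3}}\le C\,\mathcal F.\tag{4.2}$$
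By the inequalities of Talagrand, Hölder and Sobolev,
$$W^2(\rho_i,\rho_{i,\infty})+\|\tilde\rho_i\|_{5/3}^2+\|\nabla\tilde\phi\|_{5/2}^2\le C_A\,\mathcal F.\tag{4.3}$$

These bounds do not make $\int\rho_i|\nabla\phi|^2$ finite. The remainder in (2.2) supplies the missing integrability, in the spirit of Serre's compensated integrability [23].

**Lemma 11.** *If a weak solution satisfies $\mathcal F\le\delta\le A$ on $[s,s+1]$, then*
$$\int_s^{s+1}\|\tilde\rho_i\|_2^2\,dt\le C_A\,\delta .$$

*Proof.* We apply (2.2) to $f_i$ with the potential $V_i+z_i\phi_\infty$, the target $\omega=\rho_{i,\infty}$ and the force $b=-\nu j_i-z_i\rho_i\nabla\tilde\phi$. The values of $\omega$ lie in a compact subset of $(0,\infty)$. By the growth of $e$, we may take $R_*(\rho)=c\rho^2\mathbf 1_{\rho>\Lambda}$ with $\Lambda$ large.

Write $W=W(\rho_i,\omega)$. Since $\rho_i\le\min(\rho_i,\omega)+|\tilde\rho_i|$ and $|x-T|\le1$,
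$$\int|b|\,|x-T|\le C\big(\sqrt{h}+\|\nabla\tilde\phi\|_2\big)W+C\,\|\tilde\rho_i\|_{5/3}\|\nabla\tilde\phi\|_{5/2}\le C_A\delta ,$$
by (4.3). Thus $w''+c\int_{\rho_i>\Lambda}\rho_i^2\le C_A\delta$, while $|w'|\le W\sqrt{2h}\le C_A\delta$. Integration in time bounds the contribution of $\{\rho_i>\Lambda\}$. The rest is bounded by (4.2). ∎

**Lemma 12.** *Every weak solution satisfies $\mathcal F(t)+\nu\int_s^th\le\mathcal F(s)$ for $0\le s\le t$.*

*Proof.* By Lemma 11, $\nabla\phi\in L^2_{\rm loc}([0,\infty);L^5)$. So $|v|\,|\nabla\phi|\,f_i$ is integrable on bounded time intervals. Testing (4.1) with truncations of $|v|^2/2$, and using the continuity equation for the term $V_i$, we get
$$\frac d{dt}\iint(\tfrac12|v|^2+V_i)f_i=-z_i\int j_i\cdot\nabla\phi+\nu\iint\tfrac12|v|^2(G_{\rho_i}-f_i).$$
Mollifying the continuity equations, and using the duality between $L^{5/4}$ and $L^5$, gives
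$$\frac d{dt}\,\frac12\int|\nabla\phi|^2=\sum_iz_i\int j_i\cdot\nabla\phi .$$

The phase space vector field in (4.1) is divergence free and locally in $L^\infty_tW^{1,5/3}$. Bounded solutions are therefore renormalized [12]. For convex $B\in C^1([0,1])$ with $B(0)=0$, this gives
$$\frac d{dt}\iint B(f_i)=\nu\iint B'(f_i)(G_{\rho_i}-f_i)\le\nu\iint\big(B(G_{\rho_i})-B(f_i)\big).$$
By weak continuity, the three relations hold in integrated form between any two times.

Take $B(r)=\beta(\frac1n+(1-\frac2n)r)-\beta(\frac1n)$, which satisfies $\beta\le B\le0$. Let $n\to\infty$ by dominated convergence, and add the three relations. ∎

### 4.3. Proof of Theorem 10

Let $\delta:=\mathcal F(0)\le A$. The idea is to freeze a smoothed electric potential on the time interval $[0,1]$, and to treat the rest of the field as a force in Lemma 2. With a mollifier $\eta_\ell$ at scale $\ell$, set
$$\psi:=\phi_\infty+\eta_\ell*\tilde\phi(0),\qquad N(t):=\int\Big(1+\sum_i\rho_i\Big)|\nabla(\phi-\psi)|^2\,dx .$$

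*Step 1: the unfrozen field is small.* Let $\mathcal G$ be the Green function of the torus and $k_\ell:=\nabla\mathcal G-\eta_\ell*\nabla\mathcal G$. Then
$$\nabla(\phi-\psi)=k_\ell*\sum_iz_i\tilde\rho_i(t)+\eta_\ell*\nabla\mathcal G*\sum_iz_i\big(\rho_i(t)-\rho_i(0)\big).$$
By Young's inequality, the first term has $L^5$ norm at most $C\|k_\ell\|_{10/7}\sum_i\|\tilde\rho_i\|_2$. By (1.5), the second has $L^\infty$ norm at most $C_\ell(\int_0^1h)^{1/2}$. Hölder's inequality and Lemma 11 give
$$\int_0^1N\,dt\le C_A\,\|k_\ell\|_{10/7}^2\,\delta+C_\ell\int_0^1h\,dt.\tag{4.4}$$
Since $10/7<3/2$, we have $\nabla\mathcal G\in L^{10/7}$. Hence $\|k_\ell\|_{10/7}\to0$ as $\ell\to0$.

*Step 2: hypocoercivity in the frozen potential.* Let $\mathcal E_i^\psi$ be the macroscopic free energy of Section 1 for the potential $V_i+z_i\psi$. We have $\|\psi\|_\infty\le C_A$ and $\|\nabla^2\psi\|_\infty\le C_{A,\ell}$. By Lemma 6(c), Assumption (H2) holds with a constant $\lambda_M$ that depends on $A$ but *not on $\ell$*.

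In this potential, $f_i$ is an admissible curve with force $b=-\nu j_i-z_i\rho_i\nabla(\phi-\psi)$, and $\|b\|_{\rho_i}^2\le C(h+N)$. Fix $\zeta\in C_c^\infty(0,1)$ with $\int\zeta^2=1$. Testing Lemma 2 against $\zeta^2$ gives
$$\frac{\lambda_M}5\int\zeta^2\mathcal E_i^\psi\le\int\zeta^2\big(4Lh+C(h+N)\big)+2\int|\zeta\zeta'|\sqrt{8L\,\mathcal E_i^\psi h}\,.$$
By Young's inequality,
$$\int\zeta^2\,\mathcal E_i^\psi\,dt\le C_A\int_0^1N\,dt+C_{A,\ell}\int_0^1h\,dt.\tag{4.5}$$

*Step 3: return to the full free energy.* We use the convexity of the electric energy, as in the entropy sandwich of [10, 20]. By the Poisson equation,
$$\frac12\int|\nabla\phi|^2=\sum_iz_i\int\psi\rho_i+\frac12\int|\nabla(\phi-\psi)|^2+\text{a constant depending on }\psi .$$
Hence, for all densities with masses $M_i$,
$$\mathcal E=\sum_i\mathcal E_i^\psi+\frac12\int|\nabla(\phi-\psi)|^2+c_\psi .$$
Evaluating at the equilibrium shows that $c_\psi\le0$. Therefore $\mathcal F\le h+\sum_i\mathcal E_i^\psi+N$.

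Combining this with Lemma 12, (4.4) and (4.5), we get
$$\mathcal F(1)\le\int\zeta^2\mathcal F\,dt\le C_A\,\|k_\ell\|_{10/7}^2\,\delta+C_{A,\ell}\,\big(\delta-\mathcal F(1)\big).$$
Choose $\ell$ so that the first term on the right is at most $\delta/2$. Then $\mathcal F(1)\le q_A\,\mathcal F(0)$ with $q_A<1$.

Since $\mathcal F$ is nonincreasing, this estimate can be iterated. After a time depending on $A$ we have $\mathcal F\le1$, and from then on the factor $q_1$ applies. This proves the theorem with $\lambda=-\log q_1$. ∎
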